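\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\sst}{\mathrm{sst}}
\newcommand{\eu}{\mathrm{eu}}
\newcommand{\Om}{\widetilde{\Omega}}
\newcommand{\qbin}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Log}{Log}
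\DeclareMathOperator{\Tw}{Tw}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}

\title{The Cohomology of Stable Quiver Moduli\\ via Chow--Hall Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the rational cohomology groups of the moduli space of stable representations, with their mixed Hodge structures, for every quiver, stability and dimension vector. They are direct sums of Tate structures, with multiplicities given by the Tor groups of the semi-stable Chow--Hall algebra. The first Tor group accounts for the Chow groups computed by Franzen and Reineke. For symmetric quivers we obtain a closed formula for all Betti numbers in terms of quantized Donaldson--Thomas invariants. We also show that no formula of this shape holds for all quivers.
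\end{abstract}

\section{Introduction}

The stable representations of a quiver with dimension vector $d$ are parametrized by a smooth variety $M_d^{\st}$. If $d$ is coprime for the stability, the cohomology of this variety is pure, and its Betti numbers are computed in \cite{Rei03}. For general $d$, its points over finite fields are counted in \cite{Rei06,MozR}. But purity fails, and the count no longer determines the Betti numbers.

Franzen and Reineke \cite{FR} identify the Chow groups of $M_d^{\st}$, up to a polynomial variable, with the indecomposable elements of the semi-stable Chow--Hall algebra (ChowHa), a version of the Cohomological Hall algebra of \cite{KS}. Using a theorem of Efimov \cite{Efi}, they deduce that the Chow--Betti numbers for a symmetric quiver are its quantized Donaldson--Thomas invariants. For double quivers, Chen \cite{Chen} had found these invariants in the pure part of the cohomology. Both results concern only the lowest weight in each degree. The related results of \cite{MeiR,DM,BDIKP} describe the intersection cohomology of the semi-stable moduli space instead. About the remaining weights of $H^*(M_d^{\st})$, little seems to be known. For the $m$-loop quiver, Gant and Williams \cite{GW} treat $d=2$, in degrees below $4m-6$ when $m>2$.

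In this paper we determine all degrees and all weights, with no assumption on the quiver, the stability or the dimension vector.

We prove that $H^*(M_d^{\st})$ is a direct sum of Tate structures, and that the homology $\Tor^{\cA}_*(\Q,\Q)$ of the semi-stable ChowHa $\cA$ is, as a graded vector space, the free super-commutative algebra on $\bigoplus_d H^*(M_d^{\st})\otimes\Q[z]$, suitably regraded (Theorem \ref{t:main}). A class of degree $n$ and weight $2p$ appears in $\Tor_{2p-n+1}$. The description of the Chow groups in \cite{FR} is thus the $\Tor_1$-part of the statement, and the counting formula of \cite{MozR} is its Euler characteristic. For a symmetric quiver, we deduce a closed formula for the whole mixed Hodge polynomial in terms of Donaldson--Thomas invariants (Theorem \ref{t:sym}), and a version without cancellations (Corollary \ref{c:pos}). Its leading term is the equality of Donaldson--Thomas invariants and Chow--Betti numbers. For general quivers, the Tor groups cannot be replaced by a formula of this kind (Proposition \ref{p:rank} and the discussion after it).

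The proof realizes the bar complex of $\cA$ by a space of representations with real filtrations, in the spirit of the degeneration spaces of \cite{HL}. The main point is that this space has the equivariant Borel--Moore homology of the zero level of the moment map, compatibly with the Jordan--H\"older stratification. This rests on a topological analog of an inversion formula in the Hall algebra \cite[Le.\ 3.4]{Rei06}. The strata are then handled with two tools from the theory of compact group actions: a resolution with rationally acyclic fibers as in \cite{Baird}, and the argument behind the short exact sequences of \cite{Duf,AFP,Franz}.

Sections \ref{s:recall} and \ref{s:main} fix the notation and state the main theorem. The space of filtrations is introduced in Section \ref{s:filt} and compared with the moment map in Section \ref{s:moment}. Section \ref{s:JH} completes the proof. Symmetric quivers are the subject of Section \ref{s:sym}, and Section \ref{s:ex} contains examples.

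\section{Recollections on Quiver Moduli and the ChowHa}\label{s:recall}

Varieties are complex, and all Chow and (co)homology groups have rational coefficients. Let $Q$ be a finite quiver. For dimension vectors $d,e\in\Z_{\ge0}^{Q_0}$, put
$$
d\cdot e=\sum_i d_ie_i,\qquad \chi(d,e)=d\cdot e-\sum_{\alpha:i\to j}d_ie_j .
$$
The group $G_d=\prod_i\mathrm{GL}_{d_i}$ acts on $R_d=\bigoplus_{\alpha:i\to j}\Hom(\C^{d_i},\C^{d_j})$.

Fix a stability $\theta(d)=\sum_i\theta_id_i$ and a slope. After subtracting a multiple of the total dimension from $\theta$ and rescaling, we may assume that the slope is $0$. Let $\Lambda$ be the monoid of dimension vectors with $\theta(d)=0$, and let $\Lambda_+=\Lambda\setminus\{0\}$. A representation with dimension vector in $\Lambda$ is \textbf{semi-stable} if $\theta(U)\le0$ for all subrepresentations $U$. Those $U$ with $\theta(U)=0$ will be called its \textbf{subobjects}. The semi-stable representations form an abelian category closed under extensions. Its simple objects are the \textbf{stable} representations, and its semi-simple objects are the \textbf{polystable} ones.

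For $d\in\Lambda_+$, let $Y_d^{\st}\subseteq Y_d\subseteq R_d$ be the stable and the semi-stable locus. There is a good quotient $\pi:Y_d\to M_d^{\sst}$, see \cite{King}. A fiber of $\pi$ consists of the representations with given Jordan--H\"older factors, and the polystable ones form its unique closed orbit. The open subset $M_d^{\st}=\pi(Y_d^{\st})$ is empty or smooth of dimension $1-\chi(d,d)$, and $Y_d^{\st}$ is a principal $G_d/\C^\times$-bundle over it. The Leray--Hirsch theorem gives an isomorphism of mixed Hodge structures
\begin{equation}\label{e:LH}
H^*_{G_d}(Y_d^{\st})\cong H^*(M_d^{\st})\otimes\Q[z],
\end{equation}
where $z$ is the first Chern class of a character which is non-trivial on the scalars.

For a decomposition $d^*=(d^1,\dots,d^k)$ of $d$ into elements of $\Lambda_+$, let $F_{d^*}$ be the variety of all $M\in Y_d$ with a flag of subobjects $0=U_0\subset\dots\subset U_k=M$ such that $U_r/U_{r-1}$ has dimension vector $d^r$. It is induced, from a parabolic subgroup, by a vector bundle over $\prod_rY_{d^r}$. Hence it is empty or smooth of dimension $\dim R_d+\sum_{r<s}\chi(d^r,d^s)$, and
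\begin{equation}\label{e:flag}
H^*_{G_d}(F_{d^*})\cong\bigotimes_r H^*_{G_{d^r}}(Y_{d^r}).
\end{equation}
The \textbf{semi-stable ChowHa} is $\cA=\bigoplus_{d\in\Lambda}\cA_d$, where $\cA_d^p=A^p_{G_d}(Y_d)$. Its associative product $\cA_d^p\otimes\cA_e^{p'}\to\cA_{d+e}^{p+p'-\chi(d,e)}$ is given by pulling back to $F_{(d,e)}$ and pushing forward to $Y_{d+e}$. For $\theta=0$ we obtain the shuffle algebra of \cite[Thm.\ 2]{KS} on the spaces of symmetric polynomials $A^*_{G_d}(R_d)$. We use the following results of \cite[Sect.\ 5, Thm.\ 8.1, Thm.\ 9.1]{FR}.

\begin{thm}[Franzen--Reineke]\label{t:FR}
Let $d\in\Lambda_+$.
\begin{enumerate}
\item The cycle map $\cA_d\to H^*_{G_d}(Y_d)$ is bijective and compatible with the Hall products. In particular, the odd cohomology vanishes and $H^{2p}_{G_d}(Y_d)$ is a sum of copies of $\Q(-p)$.
\item The kernel of the surjection $A^*_{G_d}(R_d)\to\cA_d$ is the sum of the shuffle products $A^*_{G_e}(R_e)*A^*_{G_f}(R_f)$ with $e+f=d$ and $\theta(e)>0$.
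\item For the augmentation ideal $\cA_+$, we have $(\cA_+/\cA_+^2)_d\cong A^*_{G_d}(Y_d^{\st})\cong A^*(M_d^{\st})\otimes\Q[z]$.
\end{enumerate}
\end{thm}

\section{The Homology of the Semi-Stable ChowHa}\label{s:main}

The group $\Tor_k^{\cA}(\Q,\Q)$ is the $k$th homology of the bar complex. This complex has terms $\cA_+^{\otimes k}$, and its differential is the alternating sum of the products of adjacent factors. We place $\cA_{d^1}^{p_1}\otimes\dots\otimes\cA_{d^k}^{p_k}$ in the bidegree of its product, that is,
$$
d=\sum_r d^r,\qquad p=\sum_r p_r-\sum_{r<s}\chi(d^r,d^s).
$$
The differential preserves $(d,p)$. We write $\Tor_{k,d}^p$ for the corresponding part of the homology, which is finite-dimensional.

The plethystic exponential $\Exp$ is the continuous map on power series in $t=(t_i)_{i\in Q_0}$ without constant term which turns sums into products and sends a monomial $x=q^{a/2}u^bt^d$ to $(1-x)^{-1}$. Its inverse is denoted by $\Log$. We record the mixed Hodge numbers of $M_d^{\st}$ in the polynomial
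$$
E_d(q,u)=\sum_{n,p}(-1)^n\,h_d^{n,p}\,q^p\,u^{2p-n},\qquad h_d^{n,p}=\dim\gr^W_{2p}H^n(M_d^{\st}).
$$
No negative powers of $u$ occur, as $M_d^{\st}$ is smooth.

\begin{thm}\label{t:main}
Let $Q$ and $\theta$ be arbitrary. For all $d\in\Lambda_+$ and all $n$, the mixed Hodge structure $H^n(M_d^{\st})$ is isomorphic to $\bigoplus_p\Q(-p)^{h_d^{n,p}}$, and
\begin{equation}\label{e:main}
\Exp\Bigg(\frac{u}{q-1}\sum_{d\in\Lambda_+}q^{\chi(d,d)}E_d(q,u)\,t^d\Bigg)=\sum_{d\in\Lambda}\ \sum_{k,p}\dim\Tor^p_{k,d}\ (-u)^k\,q^{p+\chi(d,d)}\,t^d .
\end{equation}
In particular, the Poincar\'e polynomial of $M_d^{\st}$ is $E_d(v^2,-v^{-1})$.
\end{thm}

\begin{rem}\label{r:main}
By Theorem \ref{t:FR}(3), the coefficient of $u$ in \eqref{e:main} says that
$$E_d(q,0)=\sum_p\dim A^p(M_d^{\st})\,q^p.$$
At $u=1$, the right-hand side is the Euler characteristic of the bar complex, and we obtain the identity of \cite[Sect.\ 4]{MozR} with $q$ inverted. By Theorem \ref{t:FR}(2), the bar complex is an explicit complex of quotients of rings of symmetric polynomials. So each $h_d^{n,p}$ is computed from the ranks of finitely many explicit matrices.
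\end{rem}

The proof occupies the next three sections.

\section{The Space of Filtrations}\label{s:filt}

Fix $d\in\Lambda_+$ and write $Y=Y_d$ and $G=G_d$. Let $K=K_d=\prod_iU(d_i)$ and $S=H^*(BK)$. Let $\pp=\pp_d$ be the space of tuples of Hermitian $d_i\times d_i$-matrices, with the trace form. Its real dimension is $d\cdot d$.

All spaces below are locally compact and semi-algebraic, and $H_*$ denotes Borel--Moore homology, the dual of $H^*_c$. Let $\E_\C$ be the variety of tuples of injective maps $\C^{d_i}\to\C^N$, and let $\E$ be the compact manifold of isometric ones. For a block diagonal subgroup $L=\prod_rK_{d^r}$ of $K$ and an $L$-space $X$, we put
$$
H_n^L(X)=H_{n+\dim_\R\E/L}(X\times^L\E),\qquad N\gg0 .
$$
For a $K$-space $X$, push-forward along $X\times^L\E\to X\times^K\E$ gives the $S$-linear \textbf{transfer} $H_n^L(X)\to H^K_{n+\dim_\R K/L}(X)$.

For varieties with an action of the complexified group, these are the groups of \cite{EG}. We normalize their mixed Hodge structures so that an invariant subvariety of dimension $m$ has a class of type $\Q(m)$. A homogeneous map of even degree will be called a \textbf{Hodge map} if it is a morphism of mixed Hodge structures after the Tate twist dictated by its degree. The transfer is a Hodge map, because it comes from $X\times^{L_\C}\E_\C\to X\times^P\E_\C\to X\times^G\E_\C$, an affine bundle followed by a proper morphism. Here $P$ is a parabolic with Levi factor $L_\C$.

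For $\xi\in\pp$ and $t\in\R$, let $V_{\ge t}(\xi)$ be the sum of the eigenspaces of $\xi$ with eigenvalue at least $t$. We define the \textbf{space of filtrations}
$$
C=\{(M,\xi)\in Y\times\pp\mid V_{\ge t}(\xi)\text{ is a subobject of }M\text{ for all }t\}.
$$
We write $C_X$ for its part over $X\subseteq Y$, and $\Delta(M)\subseteq\pp$ for its fiber over $M$.

Let $F^k$ be the disjoint union of the $F_{d^*}$ with $k$ parts. There is a proper map
$$
\Phi:F^k\times\{t_1\ge\dots\ge t_k\}\to Y\times\pp ,
$$
where $\xi$ acts by $t_r$ on the orthogonal complement of $U_{r-1}$ in $U_r$. The union of the images is $C$, so $C$ is closed. The map $\Phi$ identifies $F^k\times\{t_1>\dots>t_k\}$ with the locus where $\xi$ has $k$ distinct eigenvalues, and on the wall $t_r=t_{r+1}$ it forgets $U_r$. The forgetful maps make $(F^k)_{k\ge2}$ a semi-simplicial variety with proper face maps and a proper augmentation to $F^1=Y$. Thus $C$ is the product of $\R$ with the open mapping cylinder of this augmentation.

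For a $G$-invariant locally closed subvariety $X\subseteq Y$, the group $H_c^*(C_X\times^K\E)$ is therefore, up to a shift by one, the relative cohomology with compact supports of an augmented semi-simplicial variety. By \cite[Sect.\ 8.3]{Del} (see also \cite[Chap.\ 5]{PS}), it carries a mixed Hodge structure. This structure is compatible with proper morphisms of such diagrams, with the long exact sequence of a closed subvariety, with the action of Chern classes, and with the spectral sequence of the filtration by $k$. The same holds for $L$ in place of $K$. We set
$$
\cB^j(X)=H^K_{2d\cdot d-j}(C_X)(-d\cdot d).
$$
As $C_{Y^{\st}}=Y^{\st}\times\R$, Poincar\'e duality gives
\begin{equation}\label{e:stable}
\cB^j(Y_d^{\st})\cong H_{G}^{j+1-2\chi(d,d)}(Y_d^{\st})(-\chi(d,d)).
\end{equation}

\begin{prop}\label{p:bar}
We have $\gr^W\cB^j(Y)\cong\bigoplus\Tor^p_{k,d}\otimes\,\Q(-p-\chi(d,d))$, the sum ranging over all $(k,p)$ with $j=2p+2\chi(d,d)-k$.
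\end{prop}

\begin{proof}
Filter $C$ by the number $k$ of eigenvalues. The first page of the spectral sequence converging to $H_n^K(C)$ consists of the groups $H^K_{n-k}(F^k)$. Its differential is the alternating sum of the push-forwards along the forgetful maps. On quotient stacks, forgetting $U_r$ is a smooth base change of $F_{(d^r,d^{r+1})}\to Y_{d^r+d^{r+1}}$. By \eqref{e:flag} and Theorem \ref{t:FR}(1), the first page is thus the bar complex. An element of bidegree $(d,p)$ is a cycle of dimension $\dim R_d-p$ on $F^k$, which gives the stated degree and type. A differential $d^r$ raises $j$ by $1$, lowers $k$ by $r$, and preserves the weight, hence $p$. It therefore vanishes for $r\ge2$.
\end{proof}

The next proof combines abelianization, as in \cite{ES}, with the power maps used for toric varieties in \cite{Tot}.

\begin{prop}\label{p:split}
The mixed Hodge structure $\cB^j(Y)$ is a direct sum of Tate structures.
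\end{prop}

\begin{proof}
Let $T\subseteq K$ be the diagonal torus, with Weyl group $W$. Let $\tilde Q$ be the quiver with one vertex for each coordinate vector of $\bigoplus_i\C^{d_i}$ and one arrow for each matrix entry of $R_d$, with the induced stability. Its representation space for the dimension vector $(1,\dots,1)$ is $R_d$, with group $T_\C$. Let $\tilde Y\supseteq Y$ be its semi-stable locus and $\tilde C$ its space of filtrations. Then $\tilde C_Y$ is the closed subset of $C$ where $\xi$ is diagonal. Restriction, push-forward and transfer give a $W$-invariant Hodge map
$$
H_*^T(\tilde C)\to H_*^T(\tilde C_Y)\to H_*^T(C)\to H_*^K(C).
$$
We claim that it is bijective on $W$-coinvariants. It suffices to check this on the first pages of the spectral sequences.

Consider $k=1$. The transfer $H_*^T(R_d)_W\to H_*^K(R_d)$ is bijective because $K/N_K(T)$ is rationally acyclic. By Theorem \ref{t:FR} for $\tilde Q$, the group $H_*^T(\tilde Y)$ is the quotient of $H_*^T(R_d)$ by the images of the $H_*^T(R_U)$. Here $U$ runs over the coordinate subspaces with $\theta(U)>0$, and $R_U$ is the space of representations preserving $U$. The transfer from $T$ to a block diagonal subgroup is onto. So these images are mapped onto the shuffle products in Theorem \ref{t:FR}(2), and $H_*^T(\tilde Y)_W\cong H_*^K(Y)$. For general $k$, the group $W$ permutes the coordinate flags of type $d^*$ transitively, with stabilizer the Weyl group of $\prod_rK_{d^r}$. The map on coinvariants is then the tensor product of the maps for $d^1,\dots,d^k$ just treated. This proves the claim.

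It remains to split $H_*^T(\tilde C)$. We compute it in a given degree with the model $(\C^N\setminus0)^{\dim T}$, for $N\gg0$. The Borel constructions of the flag spaces of $\tilde Q$ are then disjoint unions of smooth toric varieties. Squaring all coordinates defines a finite endomorphism $f$ of the whole diagram. In the relevant degrees, the cohomology of each component is generated by Chern classes of characters, so $f^*=2^c$ on $H^{2c}$. On a component of dimension $a$, we have $f_*f^*=2^a$, hence $f_*=2^m$ on $H_{2m}$. Thus $f_*$ is an endomorphism of the mixed Hodge structure $H_n^T(\tilde C)$ which acts by $2^m$ on $\gr^W_{-2m}$. Its eigenspaces give the splitting.
\end{proof}

\section{Filtrations vs.\ the Moment Map}\label{s:moment}

Define $m:R_d\to\pp$ by
$$
m(M)_i=\sum_{\alpha:j\to i}M_\alpha M_\alpha^*-\sum_{\alpha:i\to j}M_\alpha^*M_\alpha+\theta_i\,\mathrm{id},
$$
and let $Z=Z_d=m^{-1}(0)$. By \cite[Sect.\ 6]{King}, a $G$-orbit meets $Z$ if and only if it is polystable, and it then meets $Z$ in a single $K$-orbit. With $(\xi\cdot M)_\alpha=\xi_jM_\alpha-M_\alpha\xi_i$ for $\alpha:i\to j$, we have
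\begin{equation}\label{e:moment}
\langle m(M),\xi\rangle=\langle\xi\cdot M,M\rangle+\sum_i\theta_i\tr\xi_i .
\end{equation}
Suppose that $(M,\xi)\in C$. Then the last sum vanishes. Moreover, the component $M^{ts}$ of $M$ from the $s$-eigenspace to the $t$-eigenspace of $\xi$ is zero for $t<s$. Hence
\begin{equation}\label{e:positive}
\langle m(M),\xi\rangle=\sum_{t>s}(t-s)\,\|M^{ts}\|^2\ge0 .
\end{equation}
We draw two conclusions.

First, for $x\in Z$ the fiber $\Delta(x)$ is the vector space $\pp_x=\pp\cap\End(x)$. In particular, the orthogonal complement of a subobject of $x$ is a subobject. Isomorphic stable summands of $x$ are unitarily isomorphic, as they are again zeros of moment maps. So there is an isometric isomorphism
\begin{equation}\label{e:isotypic}
x\cong\bigoplus_a x_a\otimes\C^{n_a}
\end{equation}
with pairwise non-isomorphic stable $x_a$, and the stabilizer of $x$ is $G_x=K_x\exp(\pp_x)$.

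Second, the $K$-equivariant map
$$
\nu:C\to\pp,\qquad\nu(M,\xi)=m(M)+\xi,
$$
satisfies $\langle\nu(M,\xi),\xi\rangle\ge\|\xi\|^2$. Its zero set is therefore $Z\times\{0\}$, which we identify with $Z$. Let $\Theta\in H_K^{d\cdot d}(\pp,\pp\setminus0)$ be the Thom class for a fixed orientation of $\pp$.

\begin{prop}\label{p:gysin}
Let $X\subseteq Y$ be the inverse image of a locally closed subvariety of $M_d^{\sst}$. Then the cap product with $\nu^*\Theta$ is an $S$-linear isomorphism
$$\gamma:H_n^K(C_X)\to H^K_{n-d\cdot d}(Z\cap X).$$
\end{prop}

We first show that only polystable representations contribute.

\begin{lem}\label{l:vanish}
If $M\in Y$ is not polystable, then $H_c^*(\Delta(M))=0$.
\end{lem}

\begin{proof}
Let $M'\ne M$ be the sum of all stable subobjects of $M$. It meets every non-zero subobject non-trivially. Given $\xi\in\Delta(M)$, let $U$ be the first member of its flag which is not contained in $M'$. Insert $U\cap M'$ into the flag, unless it is already a member. We obtain a flag $U_\bullet$ of some type $d^*=(d^1,\dots,d^k)$ and an index $1\le j<k$ with $U_{j+1}=U$ and $U_j=U\cap M'$. Then $\xi=\Phi(U_\bullet,t)$ for a unique $t$ in
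$$
D=\{t_1>\dots>t_j\ge t_{j+1}>\dots>t_k\}\cong\R^{k-1}\times[0,\infty).
$$
The data $(d^*,j)$ divide $\Delta(M)$ into finitely many pieces. We call $(k-j,\,-\dim U_j,\,j)$ the height of $\xi$ and of its piece, and we order heights lexicographically.

Fix $(d^*,j)$. Let $\bar B$ be the projective variety of flags of subobjects of $M$ of type $d^*$ with $U_j\subseteq M'$. Let $B$ be its open subset where $U_{j+1}\cap M'=U_j$. The map $\Phi:\bar B\times\bar D\to\Delta(M)$ is proper and maps $B\times D$ bijectively onto the piece $(d^*,j)$.

We claim that all other points $(U_\bullet,t)\in\bar B\times\bar D$ are mapped to points of smaller height. The flag of $\Phi(U_\bullet,t)$ is a subflag of $U_\bullet$, so at most $k-j$ of its members are not contained in $M'$. If there are exactly $k-j$, these are $U_{j+1},\dots,U_k$, and the subobject to be inserted is $U_{j+1}\cap M'\supseteq U_j$. If this inclusion is an equality, then $U_\bullet\in B$. In that case the extended flag has at most $j$ non-zero members inside $M'$, and exactly $j$ only if $t\in D$. This proves the claim.

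It follows that each piece is homeomorphic to $B\times D$, and that its boundary lies in pieces of smaller height. So $\Delta(M)$ has a filtration by closed subsets whose successive differences are the pieces. As $H_c^*(D)=0$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:gysin}]
\textbf{Step 1: Reduction to an orbit.} On $C_X\times^K\E$, the class $\nu^*\Theta$ is a morphism $\iota_*\Q\to\Q[d\cdot d]$ in the derived category of sheaves, where $\iota$ is the inclusion of $(Z\cap X)\times^K\E$. The induced map on $H_c^*$ is dual to $\gamma$. We take the direct image with proper supports to $\pi(X)\times\E/K$ and check that it is an isomorphism on stalks. By proper base change, the map on a stalk is
$$H^*(Kx)\to H_c^{*+d\cdot d}(C_{\pi^{-1}\pi(x)})$$
for some $x\in Z$. By Lemma \ref{l:vanish} and proper base change along $C\to Y$, the target restricts isomorphically to $H_c^{*+d\cdot d}(C_{Gx})$. It is therefore enough to show that $C_{Gx}$ is a vector bundle with zero section $Kx$, for which $\nu^*\Theta$ is a Thom class.

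\textbf{Step 2: The vector bundle.} Let $G$ act on $\pp$ by $V_{\ge t}(g\star\xi)=gV_{\ge t}(\xi)$. This action is continuous, since $\pp$ is the quotient, by a proper map, of the product of the variety of complete flags with a closed Weyl chamber. The set $C$ is invariant, so $C_{Gx}\cong G\times^{G_x}\Delta(x)$. By Mostow's decomposition \cite{Mos}, the map $(k,\eta,\zeta)\mapsto ke^\eta e^\zeta$ is a homeomorphism $K\times\pp_x^\perp\times\pp_x\to G$. Hence $G/G_x\cong K\times^{K_x}\pp_x^\perp$. As $\Delta(x)=\pp_x$, we obtain a homeomorphism
$$
K\times^{K_x}(\pp_x^\perp\oplus\pp_x)\to C_{Gx},\qquad[k,\eta,\zeta]\mapsto k\,(e^\eta x,\ e^\eta\star\zeta).
$$

\textbf{Step 3: The Thom class.} We show that $\nu$ has local degree one at the origin of the fiber $\pp_x^\perp\oplus\pp_x=\pp$. For small $\eta$, the element $e^\eta$ moves any complete flag in the same way as some $k\in K$ with $\|k-1\|=O(\|\eta\|)$, uniformly in the flag. Taking a complete flag which refines that of $\zeta$, we get
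$$e^\eta\star\zeta=k\zeta k^{-1}=\zeta+O(\|\eta\|\,\|\zeta\|).$$
Using \eqref{e:moment}, together with $m(x)=0$ and $\zeta\cdot x=0$, we find
$$
\langle\nu(e^\eta x,e^\eta\star\zeta),\eta+\zeta\rangle=2\|\eta\cdot x\|^2+\|\zeta\|^2+O(\|\eta+\zeta\|^3).
$$
The map $\eta\mapsto\eta\cdot x$ is injective on $\pp_x^\perp$, so this expression is positive on a punctured neighborhood of the origin. There, the linear homotopy from $\nu$ to the identity has no zeros.
\end{proof}

\section{The Jordan--H\"older Stratification}\label{s:JH}

The \textbf{type} of $M\in Y$ is the multiset $\tau=\{d^1,\dots,d^l\}$ of dimension vectors of its Jordan--H\"older factors, and $l=|\tau|$ is its length. The set $Y^{\ge l}$ of representations of length at least $l$ is the image of $F^l$, so it is closed. The locus $Y^\tau$ of type $\tau$ is cut out of $Y^{\ge l}\setminus Y^{\ge l+1}$ by the union of the images of the $F_{d^*}$, where $d^*$ runs over the orderings of $\tau$. Hence the $Y^\tau$ with $|\tau|=l$ are closed and open in $Y^{\ge l}\setminus Y^{\ge l+1}$. The sets $Y^{\ge l+1}$ and $Y^\tau\cup Y^{\ge l+1}$ are closed unions of fibers of $\pi$, so Proposition \ref{p:gysin} applies to $Y^\tau$.

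Symmetric powers of the spaces $\cB=\bigoplus_j\cB^j$ are formed with the Koszul sign rule for $j$.

\begin{prop}\label{p:stratum}
Let $\tau$ be a type in which $e\in\Lambda_+$ occurs $m_e$ times.
\begin{enumerate}
\item There is a prime ideal $\qq_\tau\subset S$ with $\dim S/\qq_\tau=|\tau|$ whose elements act nilpotently on $\cB(Y^\tau)$, while all other elements of $S$ act injectively.
\item As graded mixed Hodge structures, $\cB(Y^\tau)\cong\bigotimes_e\Sym^{m_e}\cB(Y_e^{\st})$.
\end{enumerate}
\end{prop}

\begin{proof}
Order $\tau$ as $(d^1,\dots,d^l)$ and let $L=\prod_rK_{d^r}$. Let $\Sigma=\prod_e\mathfrak S_{m_e}\subset K$ be the group permuting blocks with equal dimension vectors. A block diagonal element of $Y^\tau$ has stable blocks, because its length is $l$. So we have closed subsets
$$
Y^\circ=\prod_rY_{d^r}^{\st}\subseteq Y^\tau,\qquad Z^\circ=Z\cap Y^\circ=\prod_r(Z_{d^r}\cap Y_{d^r}^{\st}),\qquad C^\circ=Y^\circ\times\R^l\subseteq C_{Y^\tau},
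$$
where $\R^l$ consists of those $\xi$ which are scalar on each block. The space $C^\circ$ is the product of the spaces of filtrations over the $Y_{d^r}^{\st}$. Up to reindexing and a Tate twist, $H_*^L(C^\circ)$ is therefore
$$\cV=\bigotimes_r\cB(Y_{d^r}^{\st}).$$
Let $\gamma^\circ:\cV\to H_*^L(Z^\circ)$ be the tensor product of the isomorphisms of Proposition \ref{p:gysin} for the blocks.

\textbf{Step 1: The underlying module.} Consider the proper map $(K\times^LZ^\circ)/\Sigma\to Z\cap Y^\tau$. Its fiber over $x$ is the space of unordered orthogonal decompositions of $x$ into stable subobjects. By \eqref{e:isotypic}, this is the quotient of $\prod_aU(n_a)$ by the normalizer of a maximal torus, which is rationally acyclic. By the Vietoris--Begle theorem, push-forward followed by transfer,
$$\beta:H_*^L(Z^\circ)\to H_*^K(Z\cap Y^\tau),$$
identifies its target with the $\Sigma$-coinvariants of its source.

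A transposition of two blocks with dimension vector $e$ acts on the tensor product $H_*^L(Z^\circ)$ by the Koszul rule times $(-1)^{e\cdot e}$. Indeed, the K\"unneth isomorphism arises by comparing $\E$ with the product $\E'$ of the models for the blocks, through $\E\times\E'$. On $Z^\circ\times^L\E'$, the transposition just exchanges two factors. It preserves the orientation of $\E$, as $K$ is connected. It multiplies the orientation of $\E'$ by $(-1)^{e\cdot e}$, as it exchanges two manifolds of dimension $\equiv e\cdot e$ modulo $2$.

On the other hand, $\gamma$ changes the parity of the degree on such a block by $e\cdot e$, and an odd shift interchanges symmetric and exterior powers. Thus
$$\varphi=\gamma^{-1}\beta\gamma^\circ:\cV\to\cB(Y^\tau)$$
is the projection onto the coinvariants of an $S$-linear action of $\Sigma$ by signed permutations of the factors. These coinvariants, with the mixed Hodge structure induced by $\cV$, are $\bigotimes_e\Sym^{m_e}\cB(Y_e^{\st})$. The map $\varphi$ preserves the degree $j$, because $\dim_\R K/L=d\cdot d-\sum_rd^r\cdot d^r$.

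\textbf{Step 2: Proof of (1).} Let $S_L=H^*(BL)$, and let $\rho:S_L\to\Q[z_1,\dots,z_l]$ be the restriction to the torus of blockwise scalars. Filter \eqref{e:LH} by the degree in $H^*(M^{\st})$. This gives a finite filtration of the $S_L$-module $\cV$ whose subquotients are free $\Q[z_1,\dots,z_l]$-modules, on which $S_L$ acts through $\rho$. So the elements of $\ker\rho$ act nilpotently on $\cV$, and all others act injectively. Put $\qq_\tau=S\cap\ker\rho$. As $S_L$ is finite over $S$ and $\rho$ is onto, $S/\qq_\tau$ has dimension $l$. By Step 1, the $S$-module $\cB(Y^\tau)$ is a direct summand of $\cV$. This proves (1).

\textbf{Step 3: Proof of (2).} We must show that $\varphi$ is a morphism of mixed Hodge structures, although its definition is not algebraic. We compare it with push-forward followed by transfer on the spaces of filtrations,
$$\psi:\cV=H_*^L(C^\circ)\to H_*^L(C_{Y^\tau})\to H_*^K(C_{Y^\tau}).$$
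The subspace $C^\circ$ comes from the closed $L_\C$-invariant subdiagram of $(F^k|_{Y^\tau})_k$ where $M\in Y^\circ$ and all $U_r$ are sums of blocks. This subdiagram is the product of $Y^\circ$ with a diagram of finite sets, namely the faces of the braid arrangement in $\R^l$. Its mixed Hodge structure is thus that of $\cV$, and $\psi$ is a Hodge map.

On $C^\circ$, the map $\nu$ takes values in $\pp^\circ=\bigoplus_r\pp_{d^r}$ and is the product of the maps $\nu$ for the blocks. The restriction of $\Theta$ to $\pp^\circ$ is, up to sign, the Thom class of $\pp^\circ$ times the Euler class $\eu\in S_L$ of $\pp/\pp^\circ$. The projection formula gives $\gamma\psi(v)=\pm\beta\gamma^\circ(\eu\cdot v)$, that is,
$$
\psi(v)=\pm\varphi(\eu\cdot v).
$$
Here and below, the sign depends only on the degrees of the tensor factors of $v$.

Now $\rho(\eu)=\pm\prod_{r<s}(z_s-z_r)^{d^r\cdot d^s}$ is non-zero and integral over $\rho(S)$. It therefore divides $\rho(\sigma_0)$ for some homogeneous $\sigma_0\in S\setminus\qq_\tau$. As $\ker\rho$ acts nilpotently, a power $\sigma$ of $\sigma_0$ acts on $\cV$ as $\eu\cdot f$ for some homogeneous $f\in S_L$. Then
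$$\sigma\varphi(v)=\varphi(\sigma v)=\pm\psi(fv),$$
so $\sigma\varphi$ is a Hodge map. By (1), multiplication by $\sigma$ is an injective Hodge map on $\cB(Y^\tau)$. Since morphisms of mixed Hodge structures are strict, $\varphi$ preserves both the weight and the Hodge filtration.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
We show by descending induction on $l$ that the sequence
\begin{equation}\label{e:ses}
0\to\cB(Y^{\ge l+1})\to\cB(Y^{\ge l})\to\bigoplus_{|\tau|=l}\cB(Y^\tau)\to0
\end{equation}
is exact. If $|\tau|=l<|\tau'|$, then $\qq_\tau\not\subseteq\qq_{\tau'}$ for reasons of dimension. By prime avoidance, some $\sigma\in S$ lies in all $\qq_\tau$ with $|\tau|=l$ and in no $\qq_{\tau'}$ with $|\tau'|>l$. By Proposition \ref{p:stratum}(1), it acts nilpotently on the right-hand term of \eqref{e:ses}. By the same result and the induction hypothesis, it acts injectively on the left-hand term. The connecting homomorphism is $S$-linear, so it vanishes.

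For $l=1$, we see that $\cB(Y_d^{\st})$ is a quotient of $\cB(Y_d)$. By Proposition \ref{p:split}, \eqref{e:stable} and \eqref{e:LH}, each $H^n(M_d^{\st})$ is a direct sum of Tate structures. Moreover, \eqref{e:ses} and Propositions \ref{p:split} and \ref{p:stratum}(2) give an isomorphism of graded mixed Hodge structures
$$
\Q\oplus\bigoplus_{d\in\Lambda_+}\cB(Y_d)\cong\Sym\Big(\bigoplus_{d\in\Lambda_+}\cB(Y_d^{\st})\Big).
$$
Count a summand $\Q(-a)$ of degree $j$ and dimension vector $d$ by the term $(-u)^{2a-j}q^at^d$. By Proposition \ref{p:bar}, the left-hand side gives the right-hand side of \eqref{e:main}. By \eqref{e:stable} and \eqref{e:LH}, the space $\cB(Y_d^{\st})$ gives
$$\frac{-u}{1-q}\,q^{\chi(d,d)}E_d(q,u)\,t^d.$$
The sign of each term is $(-1)^j$, so $\Sym$ corresponds to $\Exp$. This proves \eqref{e:main}.
\end{proof}

\section{Betti Numbers for Symmetric Quivers}\label{s:sym}

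Suppose that $\chi$ is symmetric, and write $(q)_n=(1-q)\cdots(1-q^n)$. The quantized Donaldson--Thomas invariants of $Q$ are the coefficients of the polynomials $\Om_d(q)$ defined by
\begin{equation}\label{e:DT}
\sum_d\frac{(-q^{1/2})^{\chi(d,d)}}{\prod_i(q)_{d_i}}\,t^d=\Exp\Bigg(\frac1{1-q}\sum_{d\ne0}(-q^{1/2})^{\chi(d,d)}\,\Om_d(q)\,t^d\Bigg).
\end{equation}
After its product is twisted by the sign of a bilinear form on dimension vectors, the shuffle algebra $\bigoplus_dA^*_{G_d}(R_d)$ becomes super-commutative for the parity $\chi(d,d)$. Efimov's theorem \cite[Thm.\ 1.1]{Efi} states that it is then free. Its space of generators $V_d$ in dimension vector $d$ has Hilbert series $\Om_d(q)/(1-q)$ for the Chow degree.

Let $\Tw$ be the linear operator which multiplies $t^d$ by $(-q^{1/2})^{\chi(d,d)}$.

\begin{thm}\label{t:sym}
For a symmetric quiver and any stability,
$$
\sum_{d\in\Lambda_+}q^{\chi(d,d)}E_d(q,u)\,t^d=\frac{q-1}{u}\,\Log\,\Tw\,\Exp\Bigg(\frac{u}{q-1}\sum_{d\in\Lambda_+}(-q^{1/2})^{\chi(d,d)}\,\Om_d(q)\,t^d\Bigg).
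$$
\end{thm}

\begin{proof}
The kernel in Theorem \ref{t:FR}(2) is spanned by those monomials in Efimov's generators which involve a generator with $\theta\ne0$. So $\cA$, with the twisted product, is free super-commutative on $V=\bigoplus_{d\in\Lambda_+}V_d$, as noted in \cite[Sect.\ 9]{FR}. The twist changes the bar complex only by a sign on each summand. By the Koszul resolution, $\Tor_*^{\cA}(\Q,\Q)$ is the free super-commutative algebra on $V$, placed in homological degree one with reversed parity. As $\chi$ is symmetric, the degree $p+\chi(d,d)/2$ is additive on tensor products. Hence
$$
\sum_{d,k,p}\dim\Tor^p_{k,d}\,(-u)^kq^p(-q^{1/2})^{\chi(d,d)}t^d=\Exp\Bigg(\frac{-u}{1-q}\sum_{d\in\Lambda_+}(-q^{1/2})^{\chi(d,d)}\Om_d(q)\,t^d\Bigg).
$$
Applying $\Tw$ turns the left-hand side into the right-hand side of \eqref{e:main}.
\end{proof}

At $u=0$, the formula reads $E_d(q,0)=\Om_d(q)$. In view of Remark \ref{r:main}, this is \cite[Thm.\ 9.2]{FR}. We now show that the higher weights are again Donaldson--Thomas invariants, of a quiver whose vertices are the Chow classes.

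Let $I$ be the union of homogeneous bases of the $A^*(M_d^{\st})$ for $d\in\Lambda_+$. For $b\in I$, define $d_b$ and $p_b$ by $b\in A^{p_b}(M^{\st}_{d_b})$. Put $\chi_b=\chi(d_b,d_b)$, and choose $\varepsilon_b\in\{0,1\}$ such that $\chi_b+\varepsilon_b$ is odd. Let $Q'$ be the symmetric quiver with vertex set $I$ and Euler form
$$\chi'(b,c)=\chi(d_b,d_c)+\delta_{bc}\,\varepsilon_b .$$
Such a quiver exists. The number of loops at $b$ is $\dim M^{\st}_{d_b}$ rounded down to an even number. For $b\ne c$, there are non-isomorphic stable representations with dimension vectors $d_b$ and $d_c$ (if $d_b=d_c$, the moduli space cannot be a point), and $-\chi(d_b,d_c)$ is the dimension of their $\Ext^1$. Only a finite part of $Q'$ is involved for any given $d$. We write $\Om'_n$ for the invariants of $Q'$, and $|n|=\sum_bn_b$.

\begin{cor}\label{c:pos}
We have
$$
E_d(q,u)=\sum_n(-u)^{|n|-1}\,q^{c(n)}\,\Om'_n(q),
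$$
where $n$ runs over the dimension vectors of $Q'$ with $\sum_bn_bd_b=d$, and
$$
c(n)=\sum_b\Big(n_bp_b+\varepsilon_b\binom{n_b}2\Big)+\frac12\Big(\sum_bn_b\chi_b-\chi(d,d)\Big).
$$
\end{cor}

\begin{proof}
Put $y_b=u\,q^{p_b+(\chi_b-\varepsilon_b)/2}\,t^{d_b}$. By Euler's two $q$-exponential identities, the plethystic exponential in Theorem \ref{t:sym} equals
$$\prod_{b\in I}\ \sum_{j\ge0}\frac{(-q^{1/2})^{\varepsilon_bj^2}}{(q)_j}\,y_b^j .$$
Applying $\Tw$ yields the left-hand side of \eqref{e:DT} for $Q'$, in the variables $y_b$. Its plethystic logarithm is $(1-q)^{-1}\sum_{n\neq0}(-q^{1/2})^{\chi'(n,n)}\Om'_n(q)\,y^n$. Now compare coefficients of $t^d$, using $\chi'(n,n)=\chi(d,d)+\sum_b\varepsilon_bn_b^2\equiv|n|$ modulo $2$.
\end{proof}

\section{Examples}\label{s:ex}

\subsection{Generators of Matrix Algebras}

For the quiver with one vertex and $m\ge2$ loops, $M_d^{\st}$ is the space of $m$-tuples generating the algebra of $d\times d$-matrices, up to conjugation. Theorem \ref{t:sym} gives its Betti numbers for all $m$ and $d$. For $d=2$, we have $\Om_2=1+q^2+\dots+q^{2\lfloor m/2\rfloor-2}$, and Corollary \ref{c:pos} yields
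$$E_2(q,u)=\Om_2(q)\,(1-uq^{m'}),$$
where $m'$ is the odd one of $m-1$ and $m$. In particular, the cohomology vanishes in all degrees $\ge4m-6$, which are the degrees not treated in \cite{GW}.

For $m=2$, we have $\Om_1=\Om_2=\Om_3=1$ and $\Om_4=1+q^2$. We obtain
\begin{align*}
E_3&=1-u(q^2+q^3)+u^2q^3,\\
E_4&=1+q^2-u(q^3+q^4+2q^5+q^7)+u^2(q^5+q^6+2q^7+q^8)-u^3(q^6+q^8).
\end{align*}
The Poincar\'e polynomials of $M_3^{\st}$ and $M_4^{\st}$ are thus $1+v^3+v^4+v^5$ and
$$1+v^4+v^5+v^7+v^8+3v^9+v^{10}+2v^{12}+2v^{13}+v^{14}.$$
The groups $H^4(M_3^{\st})$ and $H^5(M_3^{\st})$ both have weight $6$. They cancel in the counting polynomial $q^{10}-q^8$.

\subsection{Matrices of Fixed Rank}

Take two vertices with $n$ arrows in each direction, $\theta=0$ and $d=(1,r)$ with $r\le n$. Then $M_d^{\st}$ is the variety of $n\times n$-matrices of rank $r$, and $\Om_d$ is the Gaussian binomial coefficient $\qbin nr$, see \cite[Sect.\ 10.3]{FR}. A dimension vector in Corollary \ref{c:pos} consists of one vertex over $(1,r-k)$ and $k$ times the vertex over $(0,1)$. These are joined by $n-r+k$ arrows in each direction. Hence
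$$
E_d=\sum_{k=0}^r(-u)^kq^{k(n-r)+\binom{k+1}2}\qbin n{r-k}\qbin{n-r+k}k=\qbin nr\prod_{i=n-r+1}^n(1-uq^i).
$$
This agrees with the description of $M_d^{\st}$ as a bundle of Stiefel varieties over a Grassmannian which admits a section.

\subsection{Non-Symmetric Quivers}

Donaldson--Thomas invariants are defined as soon as $\chi$ is symmetric on $\Lambda$, but Theorem \ref{t:sym} does not extend to this case. Consider the four-subspace quiver, with central vertex $0$ and $\theta(d)=d_1+\dots+d_4-2d_0$. Then $\chi$ is symmetric on $\Lambda$. For $d_0=2$ and $d_1=\dots=d_4=1$, we have $M_d^{\sst}=\mathbb P^1$, so the Donaldson--Thomas polynomial is $1+q$ by \cite{MeiR}. But $M_d^{\st}$ is the complement of three points, so $E_d(q,0)=1$.

We finally show that the linear algebra in Theorem \ref{t:main} is unavoidable in general.

\begin{prop}\label{p:rank}
Let $A=(a_{rs})$ be an $n\times n$-matrix of non-negative integers with all row sums equal to $p\ge1$. There is a quiver $Q_A$ such that, for $\theta=0$ and $d=(1,\dots,1)$,
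$$h_d^{2p,p}=\dim A^p(M_d^{\st})=n-\rk A .$$
Its vertex set depends only on $n$, and its numbers of arrows are affine-linear functions of $A$.
\end{prop}

\begin{proof}
Start with base vertices $0,\dots,n$ and $p+1$ arrows from each of them to each other one. For $1\le r\le n$, add a vertex which receives $a_{rs}$ arrows from $s$, for $1\le s\le n$, and sends one arrow to $0$. For $2\le s\le s'\le n$, add a vertex which receives two arrows, from $s$ and from $s'$, and sends one arrow to $1$.

By Theorem \ref{t:FR}(3) and the shuffle formula, $A^*(M_d^{\st})$ is the quotient of $\Q[x_i\mid i\in Q_0]$ by $x_0$ and the products
$$f_J=\prod_{\alpha:i\to j,\ i\in J,\ j\notin J}(x_j-x_i),\qquad\emptyset\ne J\subsetneq Q_0 .$$
If $J$ separates two base vertices, then $\deg f_J>p$. Otherwise $f_J$ is divisible by $f_{\{w\}}$ or by $f_{Q_0\setminus\{w\}}$ for an added vertex $w$. The linear forms $f_{\{w\}}$ eliminate the variables $x_w$. So $A^p(M_d^{\st})$ is the degree $p$ part of
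$$
\Q[x_1,\dots,x_n]\Big/\Big((x_2-x_1,\dots,x_n-x_1)^2+\big(x_1^{a_{r1}}\cdots x_n^{a_{rn}}\mid1\le r\le n\big)\Big).
$$
The gradient at $(1,\dots,1)$ identifies the forms of degree $p$, modulo the first of the two ideals, with $\Q^n$. It sends the $r$th monomial to the $r$th row of $A$.
\end{proof}

Fix $Q_0$, $\theta$ and $d$, and let the numbers of arrows vary. Theorem \ref{t:sym}, like the formulas of \cite{Rei03,MozR}, expresses each coefficient of a power of $u$ as a finite sum $\sum_if_i(q)\,q^{\lambda_i}$, on each congruence class modulo $2$. The $\lambda_i$ are affine-linear in the numbers of arrows, and the $f_i$ are rational functions with poles only at zero and at roots of unity. The coefficient of $q^p$ in such a sum is piecewise quasi-polynomial in $p$ and the numbers of arrows. That is, it is a polynomial on each of finitely many intersections of a rational polyhedron with a coset of a lattice of full rank.

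Now apply Proposition \ref{p:rank} to the matrix with rows $(a+b+1,0,0)$, $(1,a,b)$ and $(a,b,1)$, where $a,b\ge0$ and $p=a+b+1$. We obtain quivers on ten vertices for which $h_d^{2p,p}$ is $1$ if $a=b^2$ and $0$ otherwise. This function is not piecewise quasi-polynomial. Indeed, some piece would contain infinitely many points of the parabola, so it would have a two-dimensional recession cone. Its points off the parabola would then be Zariski dense, which forces its polynomial to be zero. Hence no formula of the above shape holds for all quivers.

\end{document}
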